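\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{intlemnp}[thm]{Lemma}
\newenvironment{lemnp}{\begin{intlemnp}}{\qed \end{intlemnp}}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Tor}{Tor}

\title{Hierarchies and virtual fibering of two-dimensional hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a finitely presented, locally indicable group of cohomological
dimension two has a finite hierarchy if its second $L^2$-Betti number vanishes.
We deduce a virtual fibering theorem, which characterizes the mapping tori of
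fully irreducible atoroidal automorphisms of free groups, up to finite index,
by homological conditions. Neither residual finiteness nor a cubulation is
assumed.
\end{abstract}

\section{Introduction}

Call a group {\it thin} if its cohomological dimension is at most two and its
second $L^2$-Betti number vanishes. If $\phi$ is an automorphism of a finitely
generated free group $F$, then $F\rtimes_\phi\Z$ is thin and has Euler
characteristic zero. It is hyperbolic exactly when $\phi$ is {\it atoroidal},
that is, when no power of $\phi$ fixes a nontrivial conjugacy class. This
analogue of Thurston's theorem on fibered $3$-manifolds is due to Bestvina,
Feighn and Handel \cite{BFH} in the irreducible case, and to Brinkmann
\cite{Br} in general.

Thurston's theorem has a converse, namely Agol's virtual fibering theorem
\cite{Agol}. The corresponding converse for groups would say that every thin
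hyperbolic group is virtually free-by-cyclic, the free kernel being finitely
generated when the Euler characteristic $\chi$ is zero. This is known for groups
that are virtually special or virtually RFRS \cite{Ki,KL,Fi}. It is also known
for one-relator groups and for ascending HNN extensions of free groups
\cite{Li1,OAI}. In all these cases one starts from a large supply of finite
quotients or from a given hierarchy.

Our main result proves the converse in the irreducible case without either.
Throughout, {\it virtually special} means virtually compact special.

\begin{thm}\label{main}
Let $G$ be a thin hyperbolic group in which every finitely generated noncyclic
subgroup of infinite index has negative Euler characteristic. Then $G$ is
virtually special and virtually free-by-cyclic.
\end{thm}

The Euler characteristics in the statement are always defined and nonpositive
(Lemma \ref{thin}). Recall that $\phi$ is {\it fully irreducible} if no power of
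it preserves the conjugacy class of a proper nontrivial free factor. Theorem
\ref{main} gives the following characterization.

\begin{thm}\label{fiber}
For a torsion-free noncyclic group $G$, the following are equivalent.
\begin{enumerate}
\item\label{f1} A subgroup of finite index in $G$ is the mapping torus of a
fully irreducible atoroidal automorphism of a finitely generated free group.
\item\label{f2} $G$ is hyperbolic of cohomological dimension two, its
$L^2$-Betti numbers vanish, and each of its finitely generated noncyclic
subgroups with $\chi=0$ has finite index.
\end{enumerate}
\end{thm}

The implication (\ref{f1}) $\Rightarrow$ (\ref{f2}) is contained in
\cite{BFH,Lu,Mu}, and the new one is (\ref{f2}) $\Rightarrow$ (\ref{f1}). We do
not settle the reducible case, in which $G$ has a noncyclic subgroup of
infinite index with $\chi=0$.

The first step, however, needs neither irreducibility nor hyperbolicity. Say
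that the trivial group has a {\it hierarchy} of length $0$, and that a group has
a hierarchy of length $n+1$ if it is the fundamental group of a finite graph of
finitely generated groups whose vertex groups have hierarchies of length at most
$n$. The next theorem provides a substitute for the hierarchies of Haken and
Magnus.

\begin{thm}\label{hier}
Let $G$ be a finitely presented thin group that is locally indicable or
hyperbolic. Then every finitely generated subgroup of $G$ has a hierarchy of
finite length.
\end{thm}

Our main tool is the Linnell division ring $D$ of $G$. As $G$ is thin, each
class in $H^2(G;\Q G)$ has a primitive with values in $D$. The central
observation is that such a primitive, read modulo $\Q G$, is a wall in $G$. We
alternately split along this wall and along homomorphisms to $\Z$, in the
manner of Howie's towers \cite{Ho}, and an ordinal complexity on $D$ forces the
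process to end. Expanding elements of $D$ along homomorphisms to $\Z$ is also the
basis of \cite{Ki,Fi}, where the homomorphisms are supplied by finite covers. To
prove Theorem \ref{main} we run the process a second time, using only splittings
to which Wise's theorem \cite{Wise} applies. When this is impossible, a mapping
torus appears.

\section{Division rings and thin groups}\label{prelim}

This section collects the algebraic facts that we need. A {\it character} is an
epimorphism onto $\Z$, and actions on trees have no inversions.

Let $G$ be a countable locally indicable group. By \cite{JLo}, the division
closure $D$ of $\Q G$ in the algebra of affiliated operators is a Hughes-free
division ring. For $H\leq G$, let $D(H)$ be the division subring generated by
$\Q H$. We use the following properties.
\begin{enumerate}
\item[(D1)] The sum of the subspaces $gD(H)$ over the cosets $gH$ is direct.
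The $L^2$-Betti numbers of $H$ are the dimensions of the spaces $H_i(H;D)$.
\item[(D2)] If $\psi:P\to\Z$ is a character of a subgroup $P$, with kernel $K$
and $\psi(t)=1$, then $D(P)$ is the Ore division ring of the skew Laurent ring
$D(K)[t^{\pm1}]$. Hence each $x\in D(P)$ has an expansion
$\sum_{i\geq i_0}x_it^i$ with {\it coefficients} $x_i\in D(K)$.
\item[(D3)] Fix a Conradian left order on $G$. For $k=\Q$ or $\C$, let $k((G))$
be the space of formal series with well-ordered support. Left multiplication by
$\Q G$ extends to an action of $D$ on $k((G))$ \cite{Gr}.
\end{enumerate}
We embed $D$ in $\Q((G))$ by $x\mapsto x\cdot1$. Since $\Q H\to D(H)$ is a ring
epimorphism, a $\Q H$-linear map between $D(H)$-vector spaces is $D(H)$-linear.
In particular $\Q((H))$ is a $D(H)$-subspace of $\Q((G))$, and the elements of
$gD(H)$ are supported in $gH$. We write $b(H)=\dim H_1(H;D)$.

The next lemma is essentially due to Jaikin-Zapirain and Linton \cite{JLi}.

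\begin{lem}\label{thin}
Let $G$ be thin, and either locally indicable or hyperbolic. Let $H\neq1$ be a
finitely generated subgroup. Then $H$ is thin and of type $FP$, and
$\chi(H)=-b(H)$. If $G$ is hyperbolic, then $G$ is locally indicable and $H$ is
hyperbolic.
\end{lem}

\begin{proof}
We only use that $D$ is a division ring satisfying (D1). For torsion-free
hyperbolic groups this follows from \cite[Corollary A.1]{BMM}. As $G$ has
dimension at most two,
$$H_2(H;D(H))=H_2(G;\Q G\cdot D(H))\subset H_2(G;D)=0.$$
Let $0\to R\to\Z H^n\to\Z H\to\Z\to0$ be exact. Then $R$ is projective and
$D\otimes R$ embeds in $D^n$. Write $R$ as a summand of a free module. Finitely
many elements of $R$ span $D\otimes R$, and they involve finitely many
coordinates. Hence so does all of $R$, and $R$ is finitely generated. The
ordinary and the $L^2$-Euler characteristic of $H$ agree by \cite{Eck}. Thus
$\chi(H)=-b(H)\leq0$, and so $H_1(H;\Q)\neq0$. The last assertion is Gersten's
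theorem \cite{Ge}.
\end{proof}

This is our only use of the recent preprint \cite{BMM}. From now on $G$ is
finitely generated, thin and locally indicable.

In the notation of the proof, write $\Q\otimes R$ as a summand of $\Q H^r$. The
coordinates of the inclusion define $r$ classes in $H^2(H;\Q H)$, which we call
the {\it basic classes} of $H$. If they all vanish on a subgroup $U$, then
$\Q\otimes R\to\Q H^n$ splits over $\Q U$. So $U$ has rational cohomological
dimension at most one, and is free by Dunwoody's theorem \cite{DD}.

The following lemma is a version of the complexity of Dicks, Herbera and
S\'anchez \cite{DHS}. We include a proof of the form that we use.

\begin{lem}\label{kappa}
There is an ordinal valued function $\kappa$ on $D$, with
$\kappa(gxh)=\kappa(x)$ for $g,h\in G$, that has the following property. Every
$x\in D$ can be written as $gy$, with $g\in G$ and $y\in D(S)$ for a finitely
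generated subgroup $S$, in such a way that whenever $\psi$ is a character of a
subgroup $P\geq S$ with $\psi(S)\neq0$, all coefficients of $y$ satisfy
$\kappa(y_i)<\kappa(x)$.
\end{lem}

We call $S$ a {\it source} of $y$.

\begin{proof}
An {\it expression} is a formula built from monomials $\lambda g$ by sums,
products, and inverses of formulas with nonzero value. Using the natural sum
$\oplus$ and the natural product $\otimes$ of ordinals, put $\kappa(\lambda g)=1$
and
$$\kappa(f+f')=\kappa(f)\oplus\kappa(f'),\quad
\kappa(ff')=\kappa(f)\otimes\kappa(f'),\quad
\kappa(f^{-1})=\omega^{\omega^{\kappa(f)}}.$$
For $x\neq0$ let $\kappa(x)$ be the least complexity of an expression for $x$,
and put $\kappa(0)=0$. Call an expression {\it reduced} if it is built from
scalars by the operations $y'+hy''$ (with $h\in G$), $y'y''$ and $(y')^{-1}$. By
moving group elements to the left, we can rewrite any expression as $gy$, where
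$y$ is reduced and of the same complexity. Let $S$ be generated by the elements
$h$ that occur in $y$.

Suppose that these elements lie in $P$. We construct expressions for the
coefficients of $y$, by induction on $y$, such that
\begin{enumerate}
\item[(i)] the natural sum of the complexities of any finite set of
coefficients is at most $\kappa(y)$, and
\item[(ii)] each coefficient has complexity less than $\kappa(y)$ if
$\psi(S)\neq0$.
\end{enumerate}
If $\psi(S)=0$, then $y$ is its own only coefficient, so assume $\psi(S)\neq0$.

For $y=y'+hy''$, both assertions are inherited from $y'$ and $y''$, unless
$\psi$ vanishes on the elements occurring in both. In that case $\psi(h)\neq0$,
and the two terms have different degrees.

For $y=y'y''$, (i) follows from distributivity. Assertion (ii) applies to one
of the factors, say to $y'$. A coefficient of $y$ involves finitely many
coefficients of $y'$, of complexity at most some $\beta<\kappa(y')$, and it
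involves each coefficient of $y''$ at most once. So its complexity is at most
$\beta\otimes\kappa(y'')<\kappa(y)$.

For $y=(y')^{-1}$, the coefficients are polynomials in conjugates of the
coefficients of $y'$ and of the inverse of the lowest nonzero one. All of these
have complexity less than $\kappa(y)$, by (ii) for $y'$. The ordinals below
$\kappa(y)$ are closed under $\oplus$ and $\otimes$, and this gives (i) and (ii).
\end{proof}

We will often replace a tree by a better one.

\begin{lemnp}[{\cite[Theorem VI.4.4]{DD}}]\label{resolve}
If a group of type $FP_2$ acts on a tree $T$, then it acts cocompactly on a tree
with finitely generated vertex and edge stabilizers that maps equivariantly
to $T$.
\end{lemnp}

\section{Walls and hierarchies}\label{walls}

In this section we prove Theorem \ref{hier}. The argument is arranged so that it
can be used again in Section \ref{proof}.

Let $\cS$ be a conjugation invariant family of finitely generated subgroups of
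$G$ that contains the free ones. For a finitely generated $H$, call a class
$\alpha\in H^2(H;\Q G)$ {\it removable} if every finitely generated subgroup of
$H$ outside $\cS$ has a finitely generated subgroup outside $\cS$ on which
$\alpha$ vanishes. Finite sums, conjugates and right translates of removable
classes are removable. If the basic classes of $G$ are removable, then
$G\in\cS$. Indeed, otherwise we could remove them in turn and obtain a free
subgroup outside $\cS$.

Let $\delta$ be the connecting map of $0\to\Q G\to D\to D/\Q G\to0$. Since
$H^2(G;D)=0$, each basic class lies in $\delta H^1(G;V)$ for some left submodule
$V\subset D/\Q G$ that is generated by finitely many elements $x_1,\dots,x_r$ of
$D$. To show that $G\in\cS$, it is therefore enough to prove the following for
all such $V$.
\begin{equation}
\text{For every finitely generated $H$, all classes in $\delta H^1(H;V)$ are
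removable.}\tag{$*$}
\end{equation}
We do this by induction on the {\it complexity}
$\bigoplus_l\omega^{\kappa(x_l)}$ of $V$. It decreases when a generator is
replaced by finitely many elements with smaller $\kappa$.

Multiplying $x_l$ on the left by a group element, we may assume that
$x_l\in D(S_l)$, where $S_l$ is a source. Let $S=\langle S_1,\dots,S_r\rangle$.
If $S=1$ then $V=0$, so assume $S\neq1$. By (D1) we have
$V=\bigoplus_{gS}gV_S$, where $V_S$ is the $\Q S$-module generated by the $x_l$.
A cocycle $H\to V$ is the sum of finitely many components, one for each double
coset $HgS$. Treating them separately and conjugating, we only have to consider
cocycles
$$c:H\to\bigoplus_{hS\subset HS}hV_S.$$
Fix such a cocycle. For a finitely generated $J\leq H$, let $p_J$ be the
projection onto the summands $jV_S$ with $j\in J$, and put
$\alpha_J=\delta[p_J\circ c|_J]\in H^2(J;\Q G)$. We must show that $\alpha_H$ is
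removable. Conjugation by $H$ preserves the class of $c$. Hence, for finitely
generated $L\leq J$,
\begin{equation}\label{mackey}
\alpha_J|_L=\sum_j j_*\,\alpha_{j^{-1}Lj},
\end{equation}
where $j$ runs through representatives of $L\backslash J/(J\cap S)$ and almost
all terms vanish.

Since $H$ is of type $FP_2$, it acts freely and cocompactly on a $2$-complex $X$
with $H_1(X)=0$ whose $1$-skeleton is a Cayley graph. Regard $c$ as a function on
the vertices. Call an edge {\it active} if the $V_S$-component of $c$ takes
different values at its ends. As $c(hx)-c(h)=hc(x)$, the active edges form
finitely many $(H\cap S)$-orbits. The $hV_S$-component of $c$ changes precisely
along the $h$-translates of the active edges. The {\it wall} $Y$ is the
subcomplex formed by the active edges and the closed $2$-cells that contain one.
The set
$$\Sigma=\{h\in H: hY\cap Y\neq\emptyset\}$$
lies in finitely many double cosets of $S$. Let $n(J)$ be the number of these
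double cosets that meet $\Sigma\cap J$, and let
$P(J)=\langle S,\Sigma\cap J\rangle$. This group is finitely generated, but it
need not lie in $H$.

\begin{lem}\label{tree}
Let $J\leq H$ be finitely generated, and put $P=P(J)$. Then $J$ acts on a
bipartite tree, with {\rm inner} and {\rm outer} vertices, whose inner vertices
are equivariantly labelled by cosets $jP$ with $j\in J$, such that the following
hold.
\begin{enumerate}
\item $\alpha_J$ vanishes on the stabilizer of each outer vertex.
\item If $L$ fixes an inner vertex with label $P$, then the terms of
(\ref{mackey}) with $j\notin P$ vanish.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y'$ be the largest subcomplex of $X$ that contains no $J$-translate of an
active edge. Then $X=JY\cup Y'$. The inner vertices are the components of $JY$,
the outer vertices are the components of $Y'$, and the edges are the components
of $JY\cap Y'$. This graph is a tree because $X$ is connected and $H_1(X)=0$. If
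$jY$ meets $j'Y$, then $jP=j'P$. So we may give the label $jP$ to each component
of $JY$ that meets $jY$.

On a component of $Y'$, the function $p_J\circ c$ has a constant value $v$. For
$g$ in its stabilizer we get $p_Jc(g)=v-gv$, which proves the first assertion. On
a component of $JY$ with label $P$, the $jV_S$-components of $c$ with
$j\in J\setminus P$ are constant, and the second assertion follows in the same
way.
\end{proof}

\begin{lem}\label{cut}
Assume that $(*)$ holds for all modules of smaller complexity than $V$. Let
$\psi$ be a character of a subgroup $P\geq S$ with $\psi(S)\neq0$. Then
$\alpha_J$ is removable for every finitely generated $J\leq H\cap\ker\psi$.
\end{lem}

\begin{proof}
Let $K$ and $t$ be as in (D2). The cocycle $p_J\circ c$ has values in
$D(P)/\Q P$. As $J$ is of type $FP$, the class $\alpha_J$ lies in
$H^2(J;\Q P)=\bigoplus_iH^2(J;\Q K)t^i$. Let $\pi_i:D(P)\to D(K)$ be the
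$i$-th coefficient. It is left $\Q K$-linear, and the $i$-th component of
$\alpha_J$ is $\delta[\pi_i\circ p_J\circ c]$. The values of this cocycle lie in
a module generated by finitely many of the elements $\pi_i(t^mx_l)$.

If $\psi(S_l)=0$, then only $m=i$ gives a nonzero element, and it is a conjugate
of $x_l$. If $\psi(S_l)\neq0$, then all these elements have smaller $\kappa$ than
$x_l$, by Lemma \ref{kappa}. The second case occurs for some $l$. So the module
has smaller complexity than $V$, and each component of $\alpha_J$ is removable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hier}]
By Lemma \ref{thin} it suffices to find a hierarchy for a group $G$ satisfying
our standing assumptions. Let $\cS$ be the family of finitely generated subgroups
that have a finite hierarchy. By Lemma \ref{resolve}, if a finitely generated
subgroup outside $\cS$ acts on a tree, then some vertex stabilizer contains a
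finitely generated subgroup outside $\cS$. Hence a class on a group acting on a
tree is removable as soon as its restrictions to the finitely generated
subgroups of the vertex stabilizers are removable.

We show that $\alpha_J$ is removable by induction on $n(J)$. Let $P=P(J)$. By
Lemma \ref{tree} and (\ref{mackey}), it suffices to treat $\alpha_L$ for finitely
generated $L\leq J\cap P$. Choose a character $\psi$ of $P$, and let $L$ act on a
line through $\psi$. Using (\ref{mackey}) again, we see that it suffices to treat
$\alpha_{J'}$ for finitely generated $J'\leq J\cap\ker\psi$. If $\psi(S)\neq0$,
then Lemma \ref{cut} applies. Otherwise $\psi$ is a nonzero constant on one of
the double cosets counted by $n(J)$, so that $n(J')<n(J)$. This proves $(*)$, and
hence $G\in\cS$.
\end{proof}

\section{Closed and independent subgroups}

We now use the hierarchy to study cocycles with values in $D$. Let $H\leq G$ be
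finitely generated. If $H\neq1$, the space of cocycles $H\to D$ has dimension
$b(H)+1$, and it has a basis with values in $D(H)$. A subgroup $L\leq H$ is
{\it independent} if $H_1(L;D)\to H_1(H;D)$ is injective, or equivalently, if
every cocycle $L\to D$ extends to $H$. It is {\it closed} if it is the common
zero set of some cocycles $H\to D$. The {\it closure} of a subgroup is the
smallest closed subgroup containing it. For free groups, surface groups and
free-by-cyclic groups, results of the kind proved here can be found in
\cite{AJ,J,JKS}.

\begin{lem}\label{tor}
$\Tor_1^{\Q H}(D,D)=0$.
\end{lem}

\begin{proof}
We show that a $\Q H$-module $M$ which is an extension of two $D(H)$-vector
spaces is itself a $D(H)$-vector space. Then all such extensions split, and the
lemma follows by duality. We use induction on the length of a hierarchy.

Write $H$ as a graph of groups with vertex groups $H_v$ and edge groups $H_e$.
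Let $C$ be the corresponding graph of rings, formed from the $D(H_v)$ by
coproducts and HNN extensions over the $D(H_e)$. It is a free ideal ring (see
\cite{FS}). So it has a universal division ring of fractions $\cU$, obtained by
universally inverting the full matrices \cite[Chapter 7]{Cohn}. As a division
ring, $\cU$ is generated by $\Q H$, and it specializes to $D(H)$.

We claim that $\cU=D(H)$. This is a maximality property of Hughes-free rings
(compare \cite{JLo}), and it can be seen as follows. By specialization, every
expression over $H$ has a value in $\cU$, and we must show that this value is
zero whenever the value in $D$ is. Take a counterexample $y$ of least complexity.
We may assume that it is reduced and a sum. The group generated by the elements
occurring in $y$ is nontrivial, so it has a character, with kernel $K$. Let
$\cU(K)\subset\cU$ be the division subring generated by $\Q K$, and evaluate $y$
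in the skew Laurent series ring $\cU(K)((t))$. The proof of Lemma \ref{kappa}
gives the coefficients as expressions of complexity less than $\kappa(y)$, and
it depends on the ring only through which such expressions vanish. So these
expressions are the same as for $D$, and they all vanish. Thus $y=0$ in the Ore
division ring of $\cU(K)[t^{\pm1}]$. As this is the universal division ring of a
principal ideal domain that maps to $\cU$, we get $y=0$ in $\cU$. This proves
the claim.

By induction $M$ is a $D(H_v)$-vector space for every $v$. These structures are
unique, so they agree along the edges and make $M$ a $C$-module. A full matrix
acts bijectively on both ends of the extension, hence on $M$. So $M$ is a
$\cU$-module.
\end{proof}

\begin{lem}\label{closed}
Let $L$ be closed in $H$, and let $W\leq H$ be finitely generated. Then the map
$$\bigoplus_{WhL}H_1(W\cap hLh^{-1};D)\to H_1(W;D)$$
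is injective. In particular, $L$ is independent in $H$.
\end{lem}

\begin{proof}
Call a module {\it torsion-free} if it embeds in a $D$-vector space. If $M$ is a
$\Q H$-module of countable dimension, then $D\otimes_\Q M$, with the diagonal
action, is torsion-free (compare \cite{JLi}). Indeed, it is a direct sum of
copies of $D(H)\otimes M$. After choosing a $\Q$-linear embedding $M\subset\C$,
we embed this module in $\C((G))$ by
$$\Big(\sum_gx_gg\Big)\otimes m\mapsto\sum_gx_g(g^{-1}m)\,g.$$
As $H$ is thin, it follows that $\Tor_2^{\Q H}(D,M)\cong H_2(H;D\otimes M)=0$.
By taking direct limits, this holds for all $M$. So $\Tor_1^{\Q H}(D,-)$
preserves injections, and by Lemma \ref{tor} it vanishes on torsion-free modules.
Applying $D\otimes_{\Q H}-$, we see that an extension of torsion-free modules is
torsion-free.

Let $L$ be the zero set of a cocycle $c:H\to D^m$. Let $H$ act on
$E=\Q\oplus D^m$ by $h(\lambda,v)=(\lambda,hv+\lambda c(h))$, so that $L$ is the
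stabilizer of $e=(1,0)$. The kernel $E_n$ of $E^{\otimes n}\to\Q$ is filtered by
modules of the form $D^m\otimes M$, so it is torsion-free. Polynomials separate
finite subsets of an affine space. Therefore $hL\mapsto((he)^{\otimes n})_n$
embeds $Q=\ker(\Q[H/L]\to\Q)$ in $\prod_nE_n$, and $Q$ is torsion-free. The first
paragraph, applied to $W$, gives $\Tor_1^{\Q W}(D,Q)=0$, which is the assertion.
\end{proof}

If $L$ is the closure of a finitely generated subgroup $E\neq1$, it follows that
a cocycle on $L$ is determined by its restriction to $E$. Hence $b(L)\leq b(E)$,
and the inequality is strict unless $E$ is independent in $H$.

\begin{lem}\label{inert}
If $E$ and $W$ are independent in $H$, then the map
$$\bigoplus_{WgE}H_1(W\cap gEg^{-1};D)\to H_1(W;D)$$
is injective.
\end{lem}

\begin{proof}
Put $U_g=W\cap gEg^{-1}$, and take coordinates with respect to bases of the
spaces $H_1(U_g;D(U_g))$. By independence, the maps from the direct sum to
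$H_1(W;D)$, to $H_1(H;D)$ and to $H_1(E;D)$ have the same kernel. Suppose that
$z$ is a nonzero vector of minimal support in this kernel, normalized so that one
coordinate, in the block $g_0$, equals $1$. The matrix of the first map has
entries in $D(W)$. In the matrix of the third, the columns of the block $g$ have
entries in $D(E)g^{-1}$. So the coordinates of $z$ in the block $g$ lie in
$D(W)\cap gD(E)g_0^{-1}$, and are supported in $W\cap gEg_0^{-1}$. This set is
empty unless $g=g_0$. Conjugating $E$, we may thus assume that $z\in H_1(U;D)$,
where $U=W\cap E$, and that the coordinates of $z$ lie in
$D(W)\cap D(E)\subset\Q((U))$.

Compute homology with a finite projective resolution of length two over $\Q H$,
using Shapiro's lemma. A cycle representing $z$ bounds a $2$-chain with
coefficients in $\Q H\cdot D(W)$, and also one with coefficients in
$\Q H\cdot D(E)$. These chains are equal because $H_2(H;D)=0$. So their
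coefficients are supported in finitely many left cosets of $U$, which means that
they lie in $\Q H\otimes_{\Q U}\Q((U))$. Hence $z$ vanishes in
$$H_1(U;\Q((U)))=H_1(U;D(U))\otimes_{D(U)}\Q((U)),$$
a contradiction.
\end{proof}

For the rest of the paper, $G$ is hyperbolic. Call a finitely generated subgroup
{\it negative} if each of its finitely generated noncyclic subgroups has $b>0$.
Recall that quasiconvex subgroups $E,W$ of a torsion-free hyperbolic group have
finite height and quasiconvex intersection, and that $W\cap gEg^{-1}\neq1$ for
only finitely many double cosets $WgE$ \cite{GMRS}.

\begin{lem}\label{fg}
Suppose that $H$ is negative and splits as a finite graph of finitely generated
groups with locally quasiconvex vertex groups. Then every closed subgroup $L$ of
$H$ is finitely generated.
\end{lem}

\begin{proof}
We first assume that the conclusion holds for the vertex groups. Consider the
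graph of groups given by the action of $L$ on the Bass-Serre tree. Its vertex
groups are closed in the vertex stabilizers of $H$, so they are finitely
generated. By Lemma \ref{closed}, only finitely many of them have $b>0$, and the
others are cyclic. By local quasiconvexity, each vertex meets only finitely many
edges with nontrivial group.

Delete the edges with trivial group. Then $L$ is the free product of a free group
and the groups of the remaining components. Since $b(L)\leq b(H)$, the free group
has finite rank and only finitely many components have nontrivial group. Removing
the noncyclic vertices from such a component leaves finitely many connected
graphs of infinite cyclic groups. The group of each of these commensurates a
nontrivial cyclic subgroup of $G$, so it is cyclic. Thus $L$ is finitely
generated.

By induction on the length of a hierarchy, this proves the conclusion for locally
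quasiconvex negative subgroups. So our initial assumption always holds.
\end{proof}

\begin{lem}\label{drop}
Let $E$ be negative, and suppose that its closed subgroups are finitely
generated.
\begin{enumerate}
\item If $g\notin E$ and $E\cap gEg^{-1}$ is noncyclic, then
$b(\langle E,g\rangle)<b(E)$.
\item If $E'$ is finitely generated and $E\cap E'$ is noncyclic, then
$b(\langle E,E'\rangle)<b(E)+b(E')$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose noncommuting elements $u,v$ in the intersection. The closure of
$\langle u\rangle$ in $E$ is finitely generated and has $b=0$, so it is cyclic.
Hence there is a cocycle $c_0:E\to D(E)$ with $c_0(u)=0\neq c_0(v)$. In
particular, agreement on $u$ and $v$ imposes two independent conditions on a pair
of cocycles on $E$ and $E'$. This proves the second assertion.

For the first, note that a cocycle $c$ on $\langle E,g\rangle$ satisfies
$$c(w)=(1-w)c(g)+g\,c(g^{-1}wg)\qquad(w=u,v).$$
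Taking $w=u$, we see that $c$ is determined by its restriction to $E$. If $c$
extended $c_0$, the same equation would give $c(g)\in gD(E)$, and then $w=v$
would give $c_0(v)\in gD(E)$. This contradicts (D1), so the restriction map is
not onto.
\end{proof}

\section{Combination theorems}

In this section we identify the splittings that preserve virtual specialness.
Call a subgroup of $G$ {\it tame} if it is negative and virtually special.

\begin{lemnp}[\cite{KL,Li2}]\label{known}
A thin, virtually special hyperbolic group is virtually free-by-cyclic. If it
contains no ascending HNN extension of a nontrivial finitely generated free
group, then it is locally quasiconvex.
\end{lemnp}

Such an HNN extension has $\chi=0$. So tame groups are locally quasiconvex, and
their finitely generated subgroups are tame.

\begin{lem}\label{acyl}
Suppose that $H\leq G$ acts cocompactly on a tree with tame vertex and edge
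stabilizers, and that for some $n\geq1$ all segments of length $n$ have cyclic
stabilizers. Then $H$ is virtually special.
\end{lem}

\begin{proof}
By local quasiconvexity and induction on the length, there are only finitely many
orbits of oriented segments of length $n$ with nontrivial stabilizer. So if
$u\neq1$ fixes a sufficiently long segment, then some $h$ maps one of its
subsegments $\gamma$ of length $n$ to another, preserving the orientation. This
$h$ acts hyperbolically on the tree. The cyclic groups $H_\gamma$ and
$hH_\gamma h^{-1}$ both contain $u$, so $\langle u,h\rangle$ is cyclic. This is
impossible because $u$ is elliptic.

Hence the action is acylindrical, and the vertex and edge groups are quasiconvex
in $H$ by \cite{Ka}. A hyperbolic group that splits over quasiconvex subgroups
with virtually special vertex groups is virtually special \cite{Wise}.
\end{proof}

A subgroup $P$ of a group $\Pi$ is {\it cyclonormal} if $P\cap gPg^{-1}$ is
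cyclic for all $g\in\Pi\setminus P$.

\begin{lem}\label{fold}
Let $P$ be cyclonormal in $\Pi\leq G$. Let a negative subgroup $J\leq\Pi$ act on
a bipartite tree whose inner vertices are equivariantly labelled by elements of
$\Pi/P$. If every finitely generated subgroup of $J$ that fixes an outer vertex
or one of the labels is tame, then $J$ is tame.
\end{lem}

\begin{proof}
By Lemma \ref{resolve}, followed by subdividing and collapsing edges, we may
assume that the action is cocompact with finitely generated stabilizers. Among
all such trees that satisfy the hypothesis, choose one that minimizes the sum of
$b(J_e)$ over the orbits of edges.

Suppose that two edges at an outer vertex have a noncyclic common stabilizer.
Their inner ends have the same label, by cyclonormality. Folding them
equivariantly gives another tree of the same kind. The fold replaces an edge
group $E$ by $\langle E,g\rangle$, or two edge groups $E,E'$ by
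$\langle E,E'\rangle$, as in Lemma \ref{drop}. That lemma applies by Lemma
\ref{fg}, and it contradicts minimality. So all segments of length three have
cyclic stabilizers, and we apply Lemma \ref{acyl}.
\end{proof}

To deal with characters we need a compactness statement. It is a variant of the
results of Kapovich and Weidmann \cite{KW}.

\begin{lem}\label{compact}
Let $U_1,U_2,\dots$ be free subgroups of bounded rank in a torsion-free
hyperbolic group $H$, none of them quasiconvex. Then some noncyclic subgroup of
$H$ is conjugate into infinitely many $U_n$.
\end{lem}

\begin{proof}
Suppose not. We pass to subsequences freely, and ``bounded'' means bounded
independently of $n$. Choose $u_1,\dots,u_s\in H$, with $s\geq0$ maximal, such
that each $U_n$ has a basis containing conjugates of $u_1,\dots,u_s$. Consider
cocompact $U_n$-trees with trivial edge stabilizers whose nontrivial vertex
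stabilizers are the conjugates of these $s$ cyclic free factors. To the vertices
we equivariantly assign subsets of $H$: a point if the stabilizer is trivial, and
a coset $g\langle u_i\rangle$ if it is $g\langle u_i\rangle g^{-1}$. The length
of an edge is the distance between the sets at its ends. Choose these data so as
to minimize the sum of the lengths over the orbits of edges. We may assume that
the tree is minimal and has no vertices of valence two, so that the number of
orbits of edges is bounded. We may also assume that the length of each orbit is
either bounded ({\it short}) or tends to infinity ({\it long}).

Let $C$ be a component of the complement of the open long edges, and let $Y_C$ be
the union of the sets assigned to its vertices. The stabilizer of $C$ is a free
factor of $U_n$, and up to conjugacy it is generated by elements of bounded
length. By our assumption it is cyclic, and by the maximality of $s$ it is
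trivial or a vertex stabilizer. So $Y_C$ is at bounded Hausdorff distance from a
point or from a coset $g\langle u_i\rangle$.

Represent the long edges equivariantly by geodesics that realize their lengths.
Sliding an end of a long edge within $C$ cannot shorten it, so its geodesic
leaves $Y_C$ as a shortest path. We claim that two of these geodesics issuing
from $Y_C$ fellow travel for only a bounded time. If they differ by an element of
the stabilizer of $C$, this holds because nontrivial powers of $u_i$ have large
displacement far from $\langle u_i\rangle$. Otherwise, if they fellow travelled
for long, we could subdivide the first edge at a point of its first third where
they are still close, and slide the end of the second edge to the new vertex.
This would decrease the total length.

A segment in the tree now gives a path in $H$ that consists of long geodesics,
joined by geodesics along the sets $Y_C$, with bounded backtracking. For large
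$n$ these paths are uniform quasigeodesics. Hence $U_n$ is quasiconvex, a
contradiction.
\end{proof}

In the next proof we bound the ranks of segment stabilizers in order to find a
periodic end. This strategy is used for Magnus splittings in \cite{OAI}; see also
\cite{Li1}.

\begin{prop}\label{char}
Let $H\leq G$ be finitely generated, with a character $\psi$ such that all
finitely generated subgroups of $\ker\psi$ are tame. Then $H$ is virtually
special, or it contains an ascending HNN extension of a finitely generated
noncyclic free group.
\end{prop}

\begin{proof}
By \cite{BS}, $H$ is an HNN extension of a finitely generated group
$A\leq\ker\psi$ along a finitely generated subgroup $E$. Choose it so that
$d=b(E)$ is minimal. Then both copies of $E$ are independent in $A$. Indeed, if
one of them were not, we could enlarge the edge group to its closure in $A$ by
folding. This closure is finitely generated by Lemma \ref{fg}, and it has
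smaller $b$.

Let $T$ be the Bass-Serre tree, with edges directed by $\psi$. Stabilizers of
segments are finitely generated. Call an oriented segment {\it large} if its
stabilizer is noncyclic, that is, if it has $b>0$. Lemma \ref{inert} with $W=E$
shows that two edges pointing both into or both out of a vertex have a cyclic
common stabilizer. So large segments are monotone. By induction on the length,
Lemma \ref{inert} also shows that the stabilizer $H_\gamma$ of a large segment is
independent in the stabilizer of each of its vertices, and that the sum of $b$
over the $H_\gamma$-orbits of prolongations of $\gamma$ by one edge is at most
$b(H_\gamma)$. Hence, for all $n\geq1$,
\begin{equation}\label{ranks}
\sum_\gamma b(H_\gamma)\leq2d,
\end{equation}
where $\gamma$ runs through the orbits of large segments of length $n$. If there
are none for some $n$, then Lemma \ref{acyl} applies. So assume that there are
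large segments of every length.

We claim that long segments have free stabilizers. For finitely generated
$U\leq H$, the restriction of a basic class of $H$ lies in
$\bigoplus_{Ug}H^2(U;\Q Ug)$, so it has only finitely many nonzero components.
Applying this to $E$ and conjugating, we see that there is only a finite set
$\mathcal E$ of edges $e$ for which some basic class has a nonzero component at
the trivial coset of $H_e$. If $H_\gamma$ is not free, then some basic class has
a nonzero component at some coset $H_\gamma g$. It then has a nonzero component
at $H_eg$ for every edge $e$ of $\gamma$. So $g^{-1}\gamma\subset\mathcal E$,
which proves the claim.

By (\ref{ranks}) there are at most $2d$ orbits of large segments of length $n$.
One of these orbits, say that of $\gamma_n$, occurs arbitrarily often among the
subsegments of a single large segment. So $H_{\gamma_n}$ has infinite height and
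is not quasiconvex in $H$. For large $n$ it is free of rank at most $2d+1$. By
Lemma \ref{compact}, some noncyclic subgroup fixes arbitrarily long segments.
Its fixed subtree has valence at most two, so it contains a ray $\rho$, all of
whose subsegments are large.

We claim that there are only finitely many orbits of rays with noncyclic
stabilizer, and that their stabilizers are finitely generated. It suffices to
consider the rays that begin with a fixed large segment $\gamma$ whose stabilizer
is free. Fix a basis of $H_\gamma$, and form the Schreier graph of its action on
these rays. For large $m$, a given finite subgraph embeds in the Schreier graph
of the action on the large segments of length $m$ that begin with $\gamma$. By
(\ref{ranks}), the latter graph has first Betti number at most $4d$. So the same
is true of the former, and the claim follows.

Thus two subrays of $\rho$ lie in the same orbit, and we may assume that
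$h\rho\subsetneq\rho$ for some $h\in H$. The stabilizer $F$ of $\rho$ is free of
finite rank and noncyclic. We have $F\leq hFh^{-1}$ and $\psi(h)\neq0=\psi(F)$.
So $\langle F,h\rangle$ is an ascending HNN extension of $F$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We first repeat the argument of Section \ref{walls}, with Lemma \ref{fold} and
Proposition \ref{char} in place of arbitrary splittings.

\begin{prop}\label{neg}
Every negative subgroup of a thin hyperbolic group is tame.
\end{prop}

\begin{proof}
Suppose not. By Theorem \ref{hier} there is a counterexample with a hierarchy of
least length, and we may take it to be $G$. The vertex groups of the first
splitting are tame. By Lemmas \ref{resolve} and \ref{fg}, closed subgroups of
finitely generated subgroups of $G$ are finitely generated. So Lemma \ref{drop}
applies to all finitely generated subgroups of $G$.

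Let $P\leq\Pi\leq G$, with $P$ finitely generated. If $P$ is not cyclonormal in
$\Pi$, adjoin an element $g\in\Pi\setminus P$ for which $P\cap gPg^{-1}$ is
noncyclic, and repeat. Each step lowers $b$. So we arrive at a finitely generated
cyclonormal subgroup $P^+$, the {\it hull} of $P$ in $\Pi$. By construction it
lies in every cyclonormal subgroup of $\Pi$ that contains $P$. If $P'$ is
finitely generated and $P\leq P'\subsetneq P^+$, then $P^+$ is also the hull of
$P'$, and hence
\begin{equation}\label{hull}
b(P')>b(P^+).
\end{equation}

Let $\cS$ be the family of tame subgroups. We prove $(*)$ by induction on the
complexity, which gives the contradiction $G\in\cS$. Keep the notation of Section
\ref{walls}. For a finitely generated $J\leq H$, let $P^+(J)$ be the hull of
$P(J)$ in $\langle S,J\rangle$, and put $z(J)=b(P(J))-b(P^+(J))\geq0$. We show
that $\alpha_J$ is removable by lexicographic induction on $(n(J),z(J))$. Write
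$P=P(J)$ and $P^+=P^+(J)$. There are three steps.

\begin{enumerate}
\item Replace each label $jP$ in Lemma \ref{tree} by $jP^+$. By Lemma
\ref{fold}, each finitely generated subgroup of $J$ outside $\cS$ has a finitely
generated subgroup outside $\cS$ that fixes an outer vertex or a label. In the
first case $\alpha_J$ vanishes on it. So it suffices to show that $\alpha_J|_L$
is removable for finitely generated $L\leq J\cap P^+$.

\item Expand $\alpha_J|_L$ by (\ref{mackey}). If $j\notin P^+$, then
$L'=j^{-1}Lj$ meets $P^+$ in a cyclic group. We have $P(L')\leq P^+$, so we can
label the tree of $L'$ by cosets of $P^+$, and the stabilizers in $L'$ of these
labels are cyclic. The argument of the first step shows that $\alpha_{L'}$ is
removable. We are left with the classes $\alpha_L$ for finitely generated
$L\leq J\cap P^+$.

\item Choose a character $\psi$ of $P^+$. As $G$ is negative, it contains no
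ascending HNN extension of a finitely generated noncyclic free group. So by
Proposition \ref{char}, each finitely generated subgroup of $L$ outside $\cS$ has
a finitely generated subgroup outside $\cS$ that lies in $\ker\psi$. In view of
(\ref{mackey}), it suffices to treat $\alpha_{J'}$ for finitely generated
$J'\leq J\cap\ker\psi$.
\end{enumerate}

If $\psi(S)\neq0$, then Lemma \ref{cut} applies. If $n(J')<n(J)$, then the
inductive hypothesis applies. In the remaining case we have $P(J')=P$ and
$\langle S,J'\rangle\leq\ker\psi$. Hence $P\leq P^+(J')\subsetneq P^+$, and
(\ref{hull}) gives $z(J')<z(J)$. So the inductive hypothesis applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $G\neq1$. By Lemma \ref{thin}, $G$ has a character $\psi$. The
finitely generated subgroups of $\ker\psi$ are negative by hypothesis, so they
are tame by Proposition \ref{neg}. By Proposition \ref{char}, either $G$ is
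virtually special, or it contains the mapping torus $R$ of an injective
endomorphism of a finitely generated noncyclic free group.

In the second case $\chi(R)=0$, so $R$ has finite index in $G$. For the same
reason, no subgroup of infinite index in $R$ is an ascending HNN extension of a
nontrivial finitely generated free group. By \cite{Mu}, this means that the
endomorphism is irreducible and atoroidal. Hagen and Wise \cite{HW} proved that a
hyperbolic mapping torus of an irreducible monomorphism acts freely and
cocompactly on a CAT(0) cube complex. So $R$ is virtually special by
\cite{Agol}, and hence so is $G$. In both cases $G$ is virtually free-by-cyclic
by Lemma \ref{known}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fiber}]
Suppose that $F$ is free and that $F\rtimes\Z$ is finitely generated with
$\chi=0$. By (D2), $H_1(F;D(F))$ is a finitely generated torsion module over
$D(F)[t^{\pm1}]$. So it has finite dimension, and $F$ has finite rank.

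Assume (\ref{f2}). Then $G$ is thin, and by Theorem \ref{main} and this remark it
has a subgroup $F\rtimes_\phi\Z$ of finite index with $F$ finitely generated. No
ascending HNN extension of a nontrivial finitely generated free group has
infinite index in this group, or in the mapping torus of a power of $\phi$. By
\cite{Mu}, $\phi$ is fully irreducible and atoroidal.

Assume (\ref{f1}). Then $G$ has cohomological dimension two, it is hyperbolic by
\cite{BFH,Br}, and its $L^2$-Betti numbers vanish by \cite{Lu}. By the remark, a
finitely generated noncyclic subgroup of $F\rtimes_\phi\Z$ with $\chi=0$ is again
the mapping torus of an automorphism of a finitely generated free group. It has
finite index by \cite{Mu}.
\end{proof}

\end{document}
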